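\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\bxi}{{\boldsymbol{\xi}}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{\bf Neighborhoods of Moving Subvarieties\\ The Formal Principle at Very General Points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
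A compact analytic subset of a complex manifold satisfies the formal principle if its formal neighborhood determines its germ of neighborhoods. The principle can fail, and Hirschowitz proposed to derive it from the mobility of the subset. Hwang did so for general members of families of smooth unobstructed submanifolds whose normal bundles are globally generated and have sections that separate points. We prove that, in any complex manifold, every connected compact analytic subset through a very general point satisfies the formal principle. The subset may be singular, reducible or obstructed, and nothing is assumed about its normal sheaf. Hence the principle holds for the very general member of every covering family of connected subsets, and for every compact analytic subset of a homogeneous manifold. As in the proof of the Batchelor-Gawedzki Theorem, we correct a formal isomorphism order by order. The corrected map converges at one point, and we show that this forces convergence everywhere.
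\end{abstract}

\vspace{2mm}\noindent{\bf MSC 2020}: 32C22, 32G10, 58A15, 13F25

\tableofcontents

\section{Introduction}

This article deals with the passage from formal to convergent neighborhoods in complex geometry. Background on the subject can be found in the survey \cite{Kos86} and in the introduction of \cite{Hwa19}.\medskip

Let $A$ be a compact analytic subset of a complex manifold $X$. The \emph{formal principle} holds for $A$ if any isomorphism from its formal neighborhood to that of another embedded set can be approximated, to any order, by a biholomorphism of actual neighborhoods. Arnold \cite{Arn76} found an elliptic curve in a surface for which this fails, and Filip and Tosatti \cite{FT26} showed that failure occurs even in projective surfaces. Arnold's curve does not move. Hirschowitz \cite{Hir81} proposed that the principle should follow from the existence of enough deformations of $A$. We consider the generic form of this problem: \emph{if a family of connected compact analytic subsets sweeps out an open subset of $X$, does its very general member satisfy the formal principle?} The answer is yes, with no further assumption.\medskip

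The text is arranged in the following way.\medskip

Section 2 fixes the terminology and states the classical theorems that we use.

In Section 3, we prove that a formal map along a connected compact analytic set converges as soon as its Taylor series converges at a single point (Theorem \ref{Propagation}).

Section 4 contains the main result, Theorem \ref{Main}:
\begin{quote}
\emph{In any complex manifold, all the connected compact analytic subsets that violate the formal principle lie in one countable union of locally closed submanifolds of positive codimension.}
\end{quote}
The answer to the above question is Corollary \ref{Families}. For homogeneous manifolds, no genericity assumption remains (Corollary \ref{Homogeneous}).\smallskip

Most earlier results rest on a sign condition for the normal bundle. The negative case goes back to Grauert \cite{Gra62}, and the positive case to Griffiths \cite{Gri66} and Commichau--Grauert \cite{CG81}. Hirschowitz \cite{Hir81} treated submanifolds that are met by sufficiently many of their deformations. Steinbiss \cite{Ste86} and Kosarew \cite{Kos88} extended results of this positive type to certain singular spaces. Hirschowitz's conjecture, as formulated in \cite[Conjecture 1.3]{Hwa19}, concerns unobstructed submanifolds with globally generated normal bundle.

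The work closest to ours is that of Hwang \cite[Theorem 1.5]{Hwa19}. He proves the formal principle for the general member of a family under four assumptions: the members are smooth, they are unobstructed, their normal bundles are globally generated, and the sections of these bundles separate points. For bracket-generating families, convergence statements were added in \cite{Hwa24} and \cite{HH24}. We need none of the four assumptions, and only one irreducible component of $A$ has to move. On the other hand, our exceptional set is a countable union of submanifolds, whereas Hwang's, under his assumptions, is nowhere dense. We make no claim about Hirschowitz's conjecture for special members of a family.\smallskip

The proof of Theorem \ref{Main} has three steps. Let $\hat f$ be a formal isomorphism along a very general member $A$ of a covering family.

1. Maps defined on the finite order neighborhoods of the members form finite-dimensional complex spaces. These spaces may be singular, but they contain a smooth germ that depends only on their completion. Since $A$ is very general, this germ contains the family itself.

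2. It follows that the Taylor series of $\hat f$ at a point $a\in A$, together with its deformations by formal vector fields, satisfies a \emph{convergent} involutive system of differential equations. The Cartan-K\"ahler Theorem provides a holomorphic solution $\sigma$, which is only a germ at one point.

3. We then correct $\hat f$ order by order. This resembles the scheme by which Covolo, Grabowski and Poncin split $\mathbb{Z}_2^n$-supermanifolds \cite[Section 4.2]{CGP14}. Two extensions of a morphism to the next order differ by a derivation; one removes the discrepancy by means of a derivation; adic completeness gives a limit. In \cite{CGP14}, the correcting derivations come from a partition of unity. Here they are global formal vector fields along $A$, and they exist because the symbols of the differential system stabilize. The limit is a formal isomorphism along all of $A$ whose Taylor series at $a$ is given by $\sigma$. By Section 3, it converges.\medskip

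Several ideas are borrowed. The transport of Douady spaces by a formal isomorphism appears in \cite{Hir81} and \cite{Hwa19}. The use of the Cartan-K\"ahler Theorem at a general point of a family is due to Hwang, who reaches it through Morimoto's equivalence method; generic involutivity is developed in \cite{Mal05}. The invariance of singular loci and Fitting ideals under derivations goes back to \cite{Sei67} and \cite{Har74}. Section 3 combines the subharmonic functions of Hartogs and Lelong \cite{Lel51} with Siegel's use of the Schwarz lemma on compact manifolds \cite{Sie55}.

\section{Preliminaries}

Manifolds are complex, Hausdorff, second-countable and of pure dimension. Parameter manifolds, denoted by $M$, are connected. Throughout, $A$ is a compact analytic subset of an $n$-dimensional manifold $X$, and $\cI$ is its reduced ideal. We set
$$A^{(k)}=(A,\cO_X/\cI^{k+1}),\qquad \wh\cO=\varprojlim_k\cO_X/\cI^{k+1},\qquad \wh X_A=(A,\wh\cO)\;.$$

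\begin{definition}
A \emph{formal map} $\hat f:\wh X_A\to Y$ to a manifold $Y$ is a compatible sequence of holomorphic maps $A^{(k)}\to Y$. It is \emph{convergent} if it is induced by a holomorphic map defined near $A$. It is a \emph{formal isomorphism} onto $\wh Y_{A'}$ if it maps each $A^{(k)}$ isomorphically onto $A'^{(k)}$.
\end{definition}

\begin{definition}
The subset $A\subset X$ satisfies the \emph{formal principle} if, for every formal isomorphism $\hat f:\wh X_A\to\wh Y_{A'}$ and every $\ell\ge1$, some biholomorphism from a neighborhood of $A$ onto a neighborhood of $A'$ agrees with $\hat f$ on $A^{(\ell)}$.
\end{definition}

This is the strong form of the principle used in \cite{Hwa19}.

\begin{definition}
A subset of a manifold is \emph{thin} if it lies in a countable union of locally closed submanifolds of positive codimension. A property holds at a \emph{very general} point if it holds outside a thin set.
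\end{definition}

Thin sets have measure zero. Given a holomorphic map on a second-countable reduced complex space, the space is a countable union of connected locally closed submanifolds on which the map has constant rank. In particular, a map of manifolds that is nowhere a submersion has thin image.\medskip

A section $u$ of $\wh\cO$ over $A\cap U$, where $U$ is a chart, has a Taylor series $T_au$ at each point $a\in A\cap U$. Its coefficients $\partial^\alpha u(a)/\alpha!$ are holomorphic functions of $a$.

\begin{prop}\label{Identity}
If $T_au=0$, then $u$ vanishes near $a$.
\end{prop}

\begin{proof}
Each function $\partial^\alpha u|_A$ has zero germ at $a$. It therefore vanishes on all irreducible components of $A\cap U$ through $a$. Hence $T_{a'}u=0$ for all $a'$ in a neighborhood of $a$. By Krull's intersection theorem, $u$ is zero there modulo every power of $\cI$.
\end{proof}

Thus a formal map whose Taylor series at $a$ converges coincides near $a$ with the sum of this series. If this happens at every point of $A$, the sums glue near the compact set $A$, and the formal map is convergent.\medskip

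The space of \emph{formal vector fields}
$$\fg=H^0(A,\wh\cO\otimes TX)=\varprojlim_l H^0(A^{(l)},TX|_{A^{(l)}})$$
is an inverse limit of finite-dimensional spaces. We denote by $\fg[l]$ the subspace of fields that vanish on $A^{(l)}$, and by $\fg_a^k$ the subspace of fields whose $k$-jet at $a\in A$ is zero. Clearly $\fg[k]\subset\fg_a^k$. The opposite comparison is a form of Chevalley's lemma \cite{Che43}.

\begin{prop}\label{Chevalley}
If $A$ is connected, then for each $l$ there is a $k$ such that $\fg_a^k\subset\fg[l]$.
\end{prop}

\begin{proof}
The set of points where a formal vector field has zero Taylor series is closed, and it is open by Proposition \ref{Identity}. Hence $\bigcap_k\fg_a^k=0$. As $k$ grows, the images of $\fg_a^k$ in the finite-dimensional space $\fg/\fg[l]$ stabilize to a subspace $V_l$, and the maps $V_{l+1}\to V_l$ are onto. An element of $\varprojlim V_l\subset\fg$ lies in $\fg_a^k+\fg[k]=\fg_a^k$ for all $k$, so it is zero. Therefore every $V_l$ is zero.
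\end{proof}

We use exponentials in two ways. Let $\Lambda$ be a local Artin $\C$-algebra and let $t$ belong to its maximal ideal. For any $\xi\in\fg$, the finite sum $\exp(t\xi)$ defines a $\Lambda$-automorphism of $\wh X_A\times\operatorname{Spec}\Lambda$.

If $\xi\in\fg[l]$ with $l\ge1$, then $\xi$ raises the $\cI$-adic order. In this case $\exp(t\xi)$ is a formal automorphism of $\wh X_A$ for every $t\in\C$. It is the identity on $A^{(l)}$, and its Taylor coefficients are polynomials in $t$. If in addition $\xi\in\fg_a^k$ with $k\ge1$, then, in coordinates centered at $a$,
\begin{equation}\label{Exp}
\exp(t\xi)(x)=x+t\,\xi(x)+O(|x|^{k+2})\;.
\end{equation}

The next theorem collects results of Douady \cite{Dou66}, Fujiki \cite{Fuj79}, Frisch \cite{Fri67} and Pourcin \cite{Pou69}.

\begin{thm}\label{Douady}
{\rm(i)} The compact complex subspaces of $X$ are parametrized by a second-countable complex space, the Douady space, which carries a proper universal family.

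{\rm(ii)} A proper holomorphic map $\mathcal Z\to M$ is flat over the complement of a nowhere dense closed analytic subset of $M$.

{\rm(iii)} If $\mathcal Z\to M$ is proper and flat and $Y$ is a manifold, then the functor $T\mapsto\operatorname{Hom}(T\times_M\mathcal Z,Y)$ is represented by a complex space over $M$.
\end{thm}

We also need two facts on differential systems. Let $V,W$ be finite-dimensional vector spaces, $d=\dim V$, and let $G\subset S^kV^*\otimes W$, $k\ge1$, be a space of homogeneous polynomial maps. Its \emph{prolongation} is
$$G^{(1)}=\{P\in S^{k+1}V^*\otimes W:\ \partial_vP\in G\ \text{for all}\ v\in V\}\;.$$
For every basis $v_1,\ldots,v_d$ of $V$, one has Cartan's inequality
\begin{equation}\label{Cartan}
\dim G^{(1)}\le\sum_{i=0}^{d-1}\dim\{P\in G:\ \partial_{v_1}P=\ldots=\partial_{v_i}P=0\}\;.
\end{equation}
The space $G$ is \emph{involutive} if equality holds for some basis.

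\begin{thm}[Prolongation Theorem, \cite{GS64}, \cite{Mal05}]\label{Prolongation}
Let $G_k\subset S^kV^*\otimes W$, $k\ge1$, be subspaces with $G_{k+1}\subset G_k^{(1)}$. Then, for all large $k$, the space $G_k$ is involutive and $G_{k+1}=G_k^{(1)}$.
\end{thm}

Let $J^k(M,Y)$ be the manifold of $k$-jets of maps $M\to Y$. We write $(m,y_\alpha)_{|\alpha|\le k}$ for its standard coordinates and $D_i$ for the total derivatives. The \emph{symbol} $G(z)$ of a submanifold $R\subset J^k(M,Y)$ at $z\in R$ is the kernel of $T_zR\to TJ^{k-1}(M,Y)$. It consists of the homogeneous polynomial maps $P$ of degree $k$ such that
\begin{equation}\label{Symbol}
\sum_{|\alpha|=k}\frac{\partial F}{\partial y_\alpha}(z)\,\partial^\alpha P=0
\end{equation}
for all local equations $F$ of $R$.

\begin{thm}[Cartan-K\"ahler Theorem, \cite{Gol67}, \cite{Mal05}]\label{CK}
Let $R\subset J^k(M,Y)$, $k\ge1$, be a locally closed complex submanifold such that $R\to M$ is a submersion. Assume that
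\begin{itemize}
\item[\rm(i)] each $z\in R$ lifts to a $(k+1)$-jet at which $D_iF=0$, for all $i$ and all local equations $F$ of $R$;
\item[\rm(ii)] the dimensions of $G(z)$ and $G(z)^{(1)}$ do not depend on $z$;
\item[\rm(iii)] each $G(z)$ is involutive.
\end{itemize}
Then every point of $R$ is the $k$-jet of a holomorphic germ $\sigma$ such that $j^k\sigma$ takes its values in $R$.
\end{thm}

\section{Convergent formal maps}

The series $\sum_k k!\,x^{k^2}y^k$ is a formal function along the line $y=0$ of $\C^2$. It converges at the origin and diverges at $(1,0)$. We show in this section that such behavior is impossible along a connected compact set.\medskip

Let $\hat f:\wh X_A\to Y$ be a formal map whose Taylor series converges at some $a\in A$. Let $A_0$ be an irreducible component of $A$ of positive dimension through $a$. By resolution of singularities \cite{AHV18}, there is a holomorphic surjection $\nu:Z\to A_0$ from a connected compact manifold.

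Choose finitely many charts of $Z$, each containing a closed Euclidean ball $\overline B_i(3)$ of radius $3$, with the following properties. The concentric unit balls $B_i(1)$ cover $Z$. The center $z_0$ of $B_1(1)$ lies over $a$. For each $i$, the set $\nu(\overline B_i(3))$ and its image in $Y$ lie in coordinate charts, which we fix.

In these charts, let $c_{i,\alpha}(z)$ be the coefficient of index $\alpha$ of the Taylor series of $\hat f$ at $\nu(z)$. It is a vector-valued holomorphic function near $\overline B_i(3)$. Using the maximum norm on vectors, we set, for $k\ge1$,
$$\rho_{i,k}(z)=\max\Big(1,\ \max_{1\le|\alpha|\le k}|c_{i,\alpha}(z)|^{1/|\alpha|}\Big),\qquad s_k=\max_i\ \max_{\overline B_i(3)}\rho_{i,k}\;.$$
Our aim is to bound $s_k$. All constants below are independent of $k$.

\begin{lem}\label{Charts}
There is a constant $C\ge1$ such that $\rho_{i,k}\le C\rho_{j,k}$ on $\overline B_i(3)\cap\overline B_j(3)$.
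\end{lem}

\begin{proof}
Let $z$ lie in this intersection. Put $\rho=\rho_{j,k}(z)$ and $P(w)=\sum_{1\le|\alpha|\le k}c_{j,\alpha}(z)w^\alpha$. For $0<\varepsilon<1$, we have $|P|\le(1-\varepsilon)^{-n}-1$ on the polydisc of radius $\varepsilon/\rho$.

Let $\phi$ be the coordinate change from chart $i$ to chart $j$ in $X$, and $\psi$ the one from chart $j$ to chart $i$ in $Y$, recentered at $\nu(z)$ and at its image. By compactness, they are holomorphic and uniformly Lipschitz on polydiscs whose radius does not depend on $z$. Since $\rho\ge1$, there is a $\delta\in(0,1)$, independent of $z$ and $k$, such that $\psi\circ P\circ\phi$ is defined and bounded by $1$ on the polydisc of radius $\delta/\rho$. Its Taylor coefficients of orders $1$ to $k$ are the $c_{i,\alpha}(z)$. Cauchy's inequalities give $|c_{i,\alpha}(z)|\le(\rho/\delta)^{|\alpha|}$, so we can take $C=1/\delta$.
\end{proof}

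\begin{lem}\label{Harnack}
There is a constant $c>0$ such that $\sup_{B_1(1)}\rho_{1,k}\ge c\,s_k$.
\end{lem}

\begin{proof}
The function $v_i=\log(s_k/\rho_{i,k})$ is continuous, nonnegative and superharmonic on $B_i(3)$. Let $\tau_i$ be its infimum over $B_i(1)$. A point where $s_k$ is attained belongs to some $B_i(1)$. For this index, Lemma \ref{Charts} gives $\tau_i\le\log C$.

Now let $i,j$ be any indices such that $\omega=B_i(1)\cap B_j(1)$ is not empty. For $z\in B_i(1)$, the ball $B$ of center $z$ and radius $2$ in chart $i$ contains $\omega$ and lies in $B_i(3)$. Hence
$$\vol(\omega)\,\inf_\omega v_i\le\int_Bv_i\le\vol(B)\,v_i(z)\;.$$
As $v_j\le v_i+\log C$ on $\omega$, we get $\tau_j\le\log C+C'\tau_i$, where $C'$ depends only on the cover. The cover is finite and $Z$ is connected, so $\tau_1$ is bounded independently of $k$.
\end{proof}

\begin{lem}\label{Schwarz}
For each integer $N\ge1$ there is a constant $K_N\ge1$ such that $\rho_{1,k}\le2K_N+3^{-N}s_k$ on $B_1(1)$.
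\end{lem}

\begin{proof}
We drop the index $1$ and center the coordinates $x$ of $X$ at $a$. As the Taylor series at $a$ converges, there is a $K\ge1$ with $|c_\beta(z_0)|\le K^{|\beta|}$ for $\beta\ne0$, and with $|x\circ\nu|\le K$ on $\overline B(3)$. For $1\le|\alpha|\le k$, set
$$Q_\alpha=\sum_{|\beta|<N|\alpha|}\binom{\alpha+\beta}{\alpha}\,c_{\alpha+\beta}(z_0)\,(x\circ\nu)^\beta\;.$$
This is the pullback of a Taylor polynomial of $\partial^\alpha\hat f/\alpha!$ at $a$. Therefore $c_\alpha-Q_\alpha$ vanishes to order at least $N|\alpha|$ at $z_0$.

The sum has at most $2^{nN|\alpha|}$ terms, each bounded by $(2K^2)^{(N+1)|\alpha|}$ on $\overline B(3)$. Thus $|Q_\alpha|\le K_N^{|\alpha|}$, with $K_N=2^{nN}(2K^2)^{N+1}$. The Schwarz lemma, applied to $c_\alpha-Q_\alpha$, gives on $B(1)$
$$|c_\alpha|\le K_N^{|\alpha|}+3^{-N|\alpha|}\big(s_k^{|\alpha|}+K_N^{|\alpha|}\big)\le\big(2K_N+3^{-N}s_k\big)^{|\alpha|}\;,$$
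which proves the lemma.
\end{proof}

Choose $N$ with $3^{-N}\le c/2$. Lemmas \ref{Harnack} and \ref{Schwarz} give $s_k\le4K_N/c$ for all $k$. The Taylor series of $\hat f$ therefore converges at every point of $A_0$. The argument can now be repeated for each component that meets $A_0$, and so on. Together with Proposition \ref{Identity}, this proves the following theorem.

\begin{thm}\label{Propagation}
Let $A$ be a connected compact analytic subset of a manifold $X$. A formal map $\wh X_A\to Y$ whose Taylor series converges at one point of $A$ is convergent.
\end{thm}

\section{Formal principle}

By Theorem \ref{Propagation}, it is enough to modify a given formal isomorphism so that it converges at one point. We do this at a very general point, where the deformations of $A$ provide differential equations.

\subsection{Regular members}

\begin{thm}[Formal Principle at Very General Points]\label{Main}
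Every complex manifold $X$ contains a thin subset $\Sigma$ such that each connected compact analytic subset $A\subset X$ with $A\not\subset\Sigma$ satisfies the formal principle. If $X$ is projective, one can take for $\Sigma$ a countable union of algebraic subvarieties of positive codimension.
\end{thm}

To define the members of a family to which our argument applies, we need a local construction. Let $q:(H,h)\to(J,z)$ be a holomorphic map from a germ of complex space to a germ of manifold. Put $Z_0=H$. Given a subgerm $Z_i\subset H$, consider the module
$$\cF_i=\Omega^1_{Z_i}\oplus\Omega^1_{Z_i/J}\;,$$
and let $r_i$ be its minimal number of generators at $h$. Let $Z_{i+1}\subset Z_i$ be defined by the Fitting ideal $\Fitt_{r_i-1}(\cF_i)$. This ideal is generated by the coefficients of all relations among a minimal set of generators. It is proper, and it is zero exactly when $\cF_i$ is free. The chain $Z_0\supset Z_1\supset\ldots$ is stationary by Noetherianity. We call its last term the \emph{core} $S(q)$ of $q$. A hat on a germ will denote its completion at the base point.

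\begin{lem}\label{Core}
{\rm(i)} The core $S(q)$ is smooth, and $q$ has constant rank on it.

{\rm(ii)} The formal subspace $\wh S(q)\subset\wh H$ depends only on the formal map $\wh H\to\wh J$.

{\rm(iii)} Let $\theta$ and $\theta'$ be derivations of $\wh\cO_{H,h}$ and $\wh\cO_{J,z}$ such that $\theta\circ q^*=q^*\circ\theta'$. Then $\theta$ preserves the ideal of $\wh S(q)$.
\end{lem}

\begin{proof}
(i) For $S=S(q)$, both $\Omega^1_S$ and $\Omega^1_{S/J}$ are free. In a minimal embedding of $S$, freeness of $\Omega^1_S$ means that the ideal of $S$ is stable under all partial derivatives. This ideal is proper, so it is zero. Freeness of $\Omega^1_{S/J}$ then means that the rank is constant.

(ii) Completion turns modules of differentials into modules of continuous differentials, and it commutes with Fitting ideals.

(iii) Assume that $\theta$ descends to $\wh Z_i$. The Lie derivative $L$ along $\theta$ acts on $\wh\Omega^1_{Z_i}$. It sends $d(q^*u)$ to $d(q^*\theta'u)$, so it also acts on $\wh\cF_i$. Let $\omega_\lambda$ be minimal generators of this module, and write $L\omega_\kappa=\sum_\lambda b_{\kappa\lambda}\omega_\lambda$. Applying $L$ to a relation $\sum_\lambda u_\lambda\omega_\lambda=0$ gives a relation with coefficients $\theta u_\lambda+\sum_\kappa u_\kappa b_{\kappa\lambda}$. Hence $\theta u_\lambda$ lies in the ideal of $\wh Z_{i+1}$, and $\theta$ descends to $\wh Z_{i+1}$.
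\end{proof}

The derivations in (iii) are not required to vanish at the base point.

\begin{definition}
A \emph{pointed family} in $X$ consists of a connected manifold $M$, a closed analytic subset $\cU\subset M\times X$ that is proper over $M$, with set-theoretic fibers $A_m\subset X$, and a submersion $p:M\to X$ such that $p(m)\in A_m$ for all $m$.
\end{definition}

Let $\cU^{(l)}$ be the $l$-th infinitesimal neighborhood of $\cU$ in $M\times X$. By Theorem \ref{Douady}, it is flat over the complement $M_l$ of a nowhere dense analytic subset of $M$. For any manifold $Y$, there is then a complex space $H_l(Y)$ over $M_l$ that represents
$$T\mapsto\operatorname{Hom}(T\times_M\cU^{(l)},Y)\;.$$
The projection $\cU^{(l)}\to X$ defines a section $e:M_l\to H_l(X)$.

The jet space $J^k(M,Y)$ represents the analogous functor for the $k$-th neighborhood $\Delta^{(k)}$ of the diagonal of $M\times M$. For $l\ge k$, the map $\mathrm{id}\times p$ sends $\Delta^{(k)}$ into $\cU^{(l)}$. Composition with it defines a holomorphic map
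$$q^Y_{l,k}:H_l(Y)\to J^k(M,Y),\qquad(m,\phi)\mapsto j^k_m(\phi\circ p)\;.$$

\begin{definition}
A point $o\in M$ is \emph{regular} if, for all $l\ge k\ge0$, it belongs to $M_l$ and the germ of $e$ at $o$ factors through the core of the germ of $q^X_{l,k}$ at $e(o)$.
\end{definition}

\begin{lem}\label{Generic}
The non-regular points form a thin subset of $M$. If $X$ is projective and the pointed family is algebraic, they lie in a countable union of proper algebraic subsets.
\end{lem}

\begin{proof}
Fix $l\ge k$. We carry out the construction of the core globally, starting from $Z_0=H_l(X)$. Assume that $e$ factors through the closed subspace $Z_i$. Let $r_i$ be the generic rank of $e^*\cF_i$ on the connected manifold $M_l$, and define $Z_{i+1}$ by $\Fitt_{r_i-1}(\cF_i)$. All fibers of $e^*\cF_i$ have dimension at least $r_i$, and $M_l$ is reduced. Hence $e$ factors through $Z_{i+1}$.

Outside countably many proper analytic subsets of $M_l$, the fiber of each $e^*\cF_i$ has dimension exactly $r_i$. At such a point $o$, the germs of the $Z_i$ at $e(o)$ are the ones that define the core, so $e$ factors through the core. Taking the union of the exceptional sets over all $l$ and $k$ proves the first claim.

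In the algebraic case, $M_l$ is Zariski open and $H_l(X)$ is the complex space of Grothendieck's scheme of morphisms. The maps and sheaves above are then algebraic, and so are the exceptional sets.
\end{proof}

\begin{prop}\label{Regular}
If $o$ is a regular point of a pointed family and $A_o$ is connected, then $A_o$ satisfies the formal principle.
\end{prop}

This proposition implies Theorem \ref{Main}. Indeed, let $\cD$ be the reduced total space of the universal family over the Douady space of $X$. Its points are pairs made of a compact subspace and a point on it. Let $p:\cD\to X$ be the second projection. Let $\mathcal B\subset\cD$ be the set of pairs for which the support of the subspace is connected and violates the formal principle. It suffices to show that $\Sigma=p(\mathcal B)$ is thin.

Since $\cD$ is second-countable, we only have to prove that $p(\mathcal B\cap M)$ is thin for each connected locally closed submanifold $M\subset\cD$. We use induction on $\dim M$. If $p|_M$ is nowhere a submersion, then $p(M)$ is thin. Otherwise, the complement of a proper analytic subset of $M$ is the base of a pointed family. By Lemma \ref{Generic} and Proposition \ref{Regular}, the set $\mathcal B\cap M$ lies in countably many connected submanifolds of smaller dimension, and the induction hypothesis applies to them.

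For projective $X$, we run the same induction on smooth locally closed subvarieties of the universal family over the Hilbert scheme. The image of a non-dominant morphism then lies in a proper algebraic subset.\medskip

The next two subsections prove Proposition \ref{Regular}.

\subsection{Differential system}

Fix a regular point $o$ such that $A=A_o$ is connected, and a formal isomorphism $\hat f:\wh X_A\to\wh Y_{A'}$. Put $a=p(o)$. We use coordinates $m$, $x$ and $y$ centered at $o$, $a$ and $\hat f(a)$. To a finite sequence $\bxi=(\xi_1,\ldots,\xi_N)$ in $\fg$ we attach the series
\begin{equation}\label{Orbit}
\sigma_\bxi(m,t)=\hat f\circ\exp(t_1\xi_1)\circ\ldots\circ\exp(t_N\xi_N)\circ p\,(m)\ \in\ \C[[m,t]]^n\;.
\end{equation}
Its $k$-jet with respect to $m$,
$$\gamma^k_\bxi(m,t)=\big(m,(\partial_m^\alpha\sigma_\bxi(m,t))_{|\alpha|\le k}\big)\;,$$
is a formal map germ into $J^k(M,Y)$, based at $z_k=j^k_o(\hat f\circ p)$. We say that $\bxi$ is \emph{$k$-full} if it spans the finite-dimensional space $\fg/\fg_a^k$.

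The maps $\gamma^k_\bxi$ may diverge. The main point is that they nevertheless fill out a convergent submanifold.

\begin{lem}\label{Equations}
For each $k\ge0$ there is a germ of complex submanifold $R_k\subset J^k(M,Y)$ at $z_k$ such that every $\gamma^k_\bxi$ maps into $\wh R_k$. If $\bxi$ is $k$-full, then $\gamma^k_\bxi$ is a formal submersion onto $\wh R_k$.
\end{lem}

\begin{proof}
We first choose an order $l\ge k$. Let $A_{[l]}$ be the fiber of $\cU^{(l)}$ over $o$, as a complex space, and put $W_l=H^0(A_{[l]},TX|_{A_{[l]}})$. The subspaces $A_{[l]}$ and $A^{(j)}$ of $X$ are cofinal in each other, so $\fg=\varprojlim W_l$. The $W_l$ are finite-dimensional. By the Mittag-Leffler property, we can fix $l\ge k$ such that $W_l$ and $\fg$ have the same image in $W_k$. Write $q^X$ and $q^Y$ for $q^X_{l,k}$ and $q^Y_{l,k}$.

We complete $H_l(X)$ at $e(o)$, the space $H_l(Y)$ at $(o,\hat f|_{A_{[l]}})$, and the jet spaces at the images of these points. A point of $\wh H_l(X)$ with values in a local Artin algebra is a point $m$ of $\wh M$, together with a map $\phi:\cU^{(l)}_m\to X$ that deforms the inclusion of $A_{[l]}$. The source of $\phi$ is compact and its support is mapped into $A$, so $\phi$ factors through some $A^{(j)}$. It can thus be composed with $\hat f$. The same holds for jets, and for $\hat f^{-1}$. We obtain isomorphisms
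$$\hat f_*:\wh H_l(X)\to\wh H_l(Y),\qquad\hat f_*:\wh J^k(M,X)\to\wh J^k(M,Y)\;,$$
which satisfy $q^Y\circ\hat f_*=\hat f_*\circ q^X$. By Lemma \ref{Core}(ii), the first one maps $\wh S(q^X)$ onto $\wh S(q^Y)$.

In the same way, for $\xi\in\fg$, composition with $\exp(t\xi)$ defines actions of the formal additive group on $\wh H_l(X)$ and on $\wh J^k(M,X)$. The map $q^X$ is equivariant. On the complete local rings, these actions are the exponentials of two derivations as in Lemma \ref{Core}(iii). Hence $\wh S(q^X)$ is invariant. Since $o$ is regular, $e$ maps into $S(q^X)$. It follows that
$$\beta_\bxi(m,t)=\exp(t_1\xi_1)\cdots\exp(t_N\xi_N)\cdot e(m)$$
maps into $\wh S(q^X)$, and that $\hat f_*\circ\beta_\bxi$ maps into $\wh S(q^Y)$.

Define $R_k=q^Y(S(q^Y))$. By Lemma \ref{Core}(i) and the constant rank theorem, this is a germ of complex submanifold. As $\gamma^k_\bxi=q^Y\circ\hat f_*\circ\beta_\bxi$, the first claim follows.

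A first order deformation of the inclusion $A_{[l]}\to X$ differs from the trivial one by a derivation, that is, by an element of $W_l$. The Zariski tangent space of $H_l(X)$ at $e(o)$ is therefore $de(T_oM)\oplus W_l$. The map $dq^X$ sends $\eta\in W_l$ to $j^k_o(\eta\circ p)$, which depends only on the $k$-jet of $\eta$ at $a$. By the choice of $l$, this $k$-jet comes from $\fg$. If $\bxi$ is $k$-full, we conclude that $dq^X$ and $d(q^X\circ\beta_\bxi)$ have the same image. Applying $\hat f_*$, we get
$$T_{z_k}R_k\subset\im dq^Y=\im d\gamma^k_\bxi\subset T_{z_k}R_k\;,$$
which is the second claim.
\end{proof}

For $k\ge1$, let $G_k$ be the symbol of $R_k$ at $z_k$.

\begin{lem}\label{Tower}
{\rm(i)} The projections induce submersions $R_{k+1}\to R_k$ and $R_k\to M$.

{\rm(ii)} If $F$ vanishes on $R_k$, then each $D_iF$ vanishes on $R_{k+1}$. In particular, $G_{k+1}\subset G_k^{(1)}$.

{\rm(iii)} The space $G_k$ consists of the homogeneous parts of degree $k$ of the series $d_a\hat f\,(\xi\circ p)$, where $\xi\in\fg_a^{k-1}$.
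\end{lem}

\begin{proof}
Take a $(k+1)$-full sequence $\bxi$. Pullback by a formal submersion is injective. Hence a holomorphic germ $F$ vanishes on $R_k$ if and only if $F\circ\gamma^k_\bxi=0$, and likewise in order $k+1$. The map $\gamma^{k+1}_\bxi$ projects to $\gamma^k_\bxi$, and the latter projects to $m$. This gives (i). Differentiating $F\circ\gamma^k_\bxi=0$ with respect to $m_i$ gives $D_iF\circ\gamma^{k+1}_\bxi=0$, and (ii) follows.

A tangent vector to $R_k$ at $z_k$ has the form $d\gamma^k_\bxi(v,\lambda)$, with $v\in T_oM$ and $\lambda\in\C^N$. Put $\xi=\sum\lambda_i\xi_i$. The vector projects to zero in order $k-1$ if and only if $v=0$ and the series $(d\hat f\cdot\xi)\circ p$ has zero $(k-1)$-jet. Since $p$ is a submersion and $d\hat f$ is invertible, the second condition says that $\xi\in\fg_a^{k-1}$. The vector is then the part of degree $k$ of this series, which proves (iii).
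\end{proof}

By Theorem \ref{Prolongation}, there is a $k_0\ge1$ such that
\begin{equation}\label{Stable}
G_k\ \text{is involutive and}\ G_{k+1}=G_k^{(1)}\quad\text{for all}\ k\ge k_0\;.
\end{equation}
Let $k\ge k_0$. We check the hypotheses of Theorem \ref{CK} on a small representative of $R_k$.

The dimension of $G(z)$ is constant, because $R_k\to R_{k-1}$ is a submersion. For $z$ near $z_k$, the fiber of $R_{k+1}$ over $z$ is a nonempty manifold of dimension $\dim G_{k+1}$. By Lemma \ref{Tower}(ii), it lies in the set of $(k+1)$-jets over $z$ at which all $D_iF$ vanish. This proves hypothesis (i). That set is an affine space over $G(z)^{(1)}$, so
$$\dim G(z)^{(1)}\ge\dim G_{k+1}=\dim G(z_k)^{(1)}\;.$$
Upper semicontinuity gives the opposite inequality near $z_k$, and hypothesis (ii) follows. Finally, take a basis for which (\ref{Cartan}) is an equality at $z_k$. The left side of (\ref{Cartan}) is constant in $z$, and the right side is upper semicontinuous. Equality thus persists near $z_k$, which is hypothesis (iii). We have proved the following.

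\begin{prop}\label{Solution}
For each $k\ge k_0$ there is a holomorphic germ $\sigma:(M,o)\to Y$ that solves $R_k$ and satisfies $j^k_o\sigma=j^k_o(\hat f\circ p)$.
\end{prop}

\subsection{Successive corrections}

Let $\ell\ge1$ be the required order of approximation. By Proposition \ref{Chevalley}, we can fix $k\ge k_0$ such that $\fg_a^k\subset\fg[\ell]$. Let $\sigma$ be given by Proposition \ref{Solution}. We construct vector fields $\xi_r\in\fg_a^r$, $r\ge k$, such that the formal isomorphisms
$$f_k=\hat f,\qquad f_{r+1}=f_r\circ\exp(\xi_r)$$
satisfy
\begin{equation}\label{Match}
j^r_o(f_r\circ p)=j^r_o\sigma\;.
\end{equation}
The exponentials are defined because $\xi_r\in\fg[\ell]$. Equation (\ref{Match}) holds for $r=k$. Assume that $f_r$ has been constructed.\medskip

The series $\tau=f_r\circ p$ is a formal solution of $R_k$. To see this, take $\bxi=(\xi_k,\ldots,\xi_{r-1})$ in (\ref{Orbit}). The coefficients of $\sigma_\bxi$, as a series in $m$, are polynomials in $t$. By (\ref{Exp}), those of order at most $k$ do not depend on $t$, so $\gamma^k_\bxi(0,t)=z_k$. For any equation $F$ of $R_k$, the identity $F\circ\gamma^k_\bxi=0$ of Lemma \ref{Equations} therefore holds in $\C[t][[m]]$. Setting all $t_i$ equal to $1$ gives $F(j^k\tau)=0$.\medskip

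By (\ref{Match}), we have $\sigma-\tau=P+O(|m|^{r+2})$, where $P$ is homogeneous of degree $r+1$. For every equation $F$ of $R_k$,
$$0=F(j^k\sigma)-F(j^k\tau)=\sum_{|\alpha|=k}\frac{\partial F}{\partial y_\alpha}(z_k)\,\partial^\alpha P+O(|m|^{r+2-k})\;.$$
The sum is homogeneous of degree $r+1-k$, so it vanishes. By (\ref{Symbol}), all derivatives of order $r+1-k$ of $P$ belong to $G_k$. Repeated use of (\ref{Stable}) gives $P\in G_{r+1}$.

By Lemma \ref{Tower}(iii), this local discrepancy comes from a global derivation: there is a $\xi_r\in\fg_a^r$ such that $P$ is the part of degree $r+1$ of $d_a\hat f\,(\xi_r\circ p)$. Since $d_af_r=d_a\hat f$, formula (\ref{Exp}) gives
$$f_r\circ\exp(\xi_r)\circ p=\tau+P+O(|m|^{r+2})\;.$$
This is (\ref{Match}) in order $r+1$, and the induction is complete.\medskip

We now pass to the limit. For each $l$, Proposition \ref{Chevalley} shows that $\xi_r\in\fg[l]$ for all large $r$. The sequence $f_r$ is therefore stationary on each $A^{(l)}$, and it defines a formal isomorphism $f:\wh X_A\to\wh Y_{A'}$. This isomorphism agrees with $\hat f$ on $A^{(\ell)}$, and (\ref{Match}) gives $T_af\circ p=\sigma$. Composing with a local holomorphic section of $p$ through $o$, we see that $T_af$ converges.

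By Theorem \ref{Propagation}, $f$ is induced by a holomorphic map defined near $A$. This map has invertible differential along $A$ and sends the compact set $A$ bijectively onto $A'$. It is thus a biholomorphism from a neighborhood of $A$ onto a neighborhood of $A'$. This proves Proposition \ref{Regular}, and with it Theorem \ref{Main}.

\subsection{Covering families}

Let $\cU\subset M\times X$ be a closed analytic subset that is proper over $M$ and has connected fibers $A_m$. We call it a \emph{covering family} if some irreducible component $\cV$ of $\cU$ maps onto $M$ and has an image in $X$ with nonempty interior.

\begin{cor}\label{Families}
The very general member of any covering family satisfies the formal principle.
\end{cor}

\begin{proof}
The map $\cV\to X$ is a submersion outside a proper analytic subset of the smooth locus of $\cV$. The preimage of $\Sigma$ in $\cV$ is therefore covered by countably many connected submanifolds $E_i$ of dimension less than $\dim\cV$. We may assume that each map $E_i\to M$ has constant rank. The images of those maps that are not submersions form a thin subset of $M$.

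For $m$ outside this subset, the fiber of each $E_i$ over $m$ has dimension less than $\dim\cV-\dim M$. The fiber of $\cV$ over $m$ has at least this dimension, so the $E_i$ do not cover it. Hence $A_m\not\subset\Sigma$, and Theorem \ref{Main} applies.
\end{proof}

\begin{cor}\label{Homogeneous}
Let $A\subset X$ be a connected compact analytic subset. If the holomorphic vector fields defined near $A$ span $T_aX$ at one point $a\in A$, then $A$ satisfies the formal principle. In particular, the principle holds for every compact analytic subset of a homogeneous complex manifold.
\end{cor}

\begin{proof}
For small times, compositions of the flows of these vector fields are biholomorphisms defined near $A$. They move $a$ over an open set, so one of them, say $\phi$, satisfies $\phi(a)\notin\Sigma$. Then $\phi(A)$ satisfies the formal principle, and so does $A$. In the homogeneous case, this applies to each connected component.
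\end{proof}

\begin{remark}
The set $\Sigma$ in Theorem \ref{Main} and the covering condition in Corollary \ref{Families} cannot be omitted.
\end{remark}

Indeed, let $C\subset S$ be a curve in a surface that violates the formal principle, as in \cite{Arn76} or \cite{FT26}. For $X=S$, the set $\Sigma$ must contain $C$. Moreover, every member of the family $C\times\{t\}\subset S\times\C$ violates the principle. If $\hat f:\wh S_C\to\wh S'_{C'}$ is a formal isomorphism, then a holomorphic approximation of $\hat f\times\mathrm{id}$, restricted to $S\times\{t\}$ and projected to $S'$, would be a holomorphic approximation of $\hat f$.

\end{document}
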